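\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\C}{{\bf C}}
\newcommand{\F}{{\bf F}}
\newcommand{\pp}{{\bf P}}
\newcommand{\hh}{{\cal H}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Zero Estimates and Cutoff on Congruence Quotients of Semisimple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a finitely supported random walk on a group of integer matrices whose Zariski closure is connected and semisimple. We prove that its reduction modulo $p$ has cutoff as $p$ runs over a set of primes of density one, and we compute the cutoff time. The algebraic group may be of any type and need not be split or simple, and the subgroup may be thin. The proof rests on a zero estimate for random walks, with optimal exponent.
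\end{abstract}

\section*{Introduction}

A sequence of finite Markov chains has {\em cutoff} if the total variation distance to equilibrium falls from nearly $1$ to nearly $0$ over a period which is negligible compared to the mixing time. Peres conjectured that this happens for the simple random walk on every family of vertex--transitive expanders (see \cite{LP} and \cite{Sa} \S 2.2). Lubetzky and Peres \cite{LP} proved it for Ramanujan graphs. A much larger supply of transitive expanders is obtained by reducing a fixed set of integer matrices modulo primes, by the work of Bourgain and Gamburd \cite{BG} and of Salehi Golsefidy and Varj\'u \cite{SV}. Their spectral gap determines the mixing time only up to a constant factor. We prove cutoff for these graphs, for every connected semisimple group, outside a sparse set of primes.

\medskip

Throughout, $\mu$ is a probability measure on $\GL_N(\Z)$ with finite support $S$, and $\Gamma$ is the group generated by $S$. We assume that the Zariski closure $G$ of $\Gamma$ is connected and semisimple, of dimension $d\geq 1$. To rule out periodicity we also assume either that $\mu(1)>0$, or that $\mu$ is symmetric and $G$ is simply connected. We write $\mu^n$ for the $n$-th convolution power of $\mu$. Let $\Gamma_p$ and $\mu_p$ be the reductions of $\Gamma$ and $\mu$ modulo $p$, let $u_p$ be the uniform probability on $\Gamma_p$, and put
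$$
\Delta_p(t)=\|\mu_p^{\lfloor t\rfloor}-u_p\|_{\rm TV}.
$$
The cutoff time involves the entropy of the walk on each quotient of $G$.

\begin{definition}
Write the adjoint group of $G$ as a product $\bar G=F_1\times\cdots\times F_b$ of $\Q$--simple groups. For $\emptyset\neq I\subset\{1,\ldots,b\}$ let $\varphi_I:G\to\prod_{m\in I}F_m$ be the projection and $d_I$ the dimension of its image. Let
$$
h_I=\lim_{n\to\infty}\frac{1}{n}{\rm Ent}\left((\varphi_I)_*\mu^n\right)
$$
be the Avez entropy of the projected walk, where ${\rm Ent}$ is Shannon entropy. We set
$$
\kappa=\max_I \frac{d_I}{h_I}.
$$
\label{kappa}
\end{definition}

The groups $\varphi_I(\Gamma)$ are not amenable, so each $h_I$ is positive \cite{KV}. Our main theorem says that the walk mixes at time $\kappa\log p$.

\begin{theorem}
Let $0<\epsilon<1$.
\begin{itemize}
\item[$(i)$] We have $\Delta_p((1-\epsilon)\kappa\log p)\to 1$ as $p\to\infty$.
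\item[$(ii)$] There is $c=c(\mu,\epsilon)>0$ such that
$$
\Delta_p((1+\epsilon)\kappa\log p)\leq\epsilon
$$
for all primes $p\leq x$ with at most $O(x^{1-c})$ exceptions.
\end{itemize}
\label{main}
\end{theorem}

\begin{cor}
Along a set of primes of density one, the walk $\mu_p$ has cutoff at time $\kappa\log p$. If $\bar G$ is $\Q$--simple, this time is asymptotic to $h^{-1}\log|\Gamma_p|$, where $h$ is the Avez entropy of $\mu$.
\label{cutoff}
\end{cor}

For example, suppose that $\bar G$ is $\Q$--simple, that $\Gamma$ is free, and that $\mu$ is uniform on the $k$ elements of a basis and its inverses. The cutoff time is then $\frac{k}{k-2}\log_{k-1}|\Gamma_p|$, the same as on a Ramanujan graph and the least possible for a $k$--regular graph. Product measures on products of groups show that the maximum in Definition \ref{kappa} is needed in general.

\medskip

We deduce Theorem \ref{main} from a statement in characteristic zero. We identify $G$ with $G(\C)$, a closed subvariety of the affine space of $N\times N$ matrices, and compute degrees in this space.

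\begin{theorem}
Let $\epsilon,\delta>0$ and let $n$ be large in terms of $\mu,\epsilon,\delta$. If $Z\subset G$ is Zariski closed, of pure dimension $k<d$, and $\mu^n(Z)\geq\delta$, then
$$
\deg Z\geq \exp\left((1-\epsilon)\frac{(d-k)n}{\kappa}\right).
$$
\label{zero}
\end{theorem}

For hypersurfaces the exponent cannot be improved. Indeed most of $(\varphi_I)_*\mu^n$ is carried by $e^{(h_I+o(1))n}$ points, and by linear algebra these lie on a hypersurface of degree at most $e^{(h_I/d_I+o(1))n}$.

\medskip

To prove Theorem \ref{zero} we remove a block of steps from the walk and translate the components of $Z$ accordingly. Either the translates are cut down to smaller dimension, or many of them coincide. In the second case we need to know how fast the walk enlarges a finite subset of $G/H$, where $H$ is the stabilizer of a component. This is the most delicate point, since $H$ is arbitrary, and we settle it by a Kakeya inequality for cosets.

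In \S\ref{back} we collect the results which we quote and discuss earlier work. In \S\ref{hom} we prove the Kakeya inequality and the estimate on $G/H$. The three statements above are proved in \S\ref{proofs}.

\section{Background}\label{back}

We recall what we need about the walk (\S\ref{red}) and about Hilbert functions (\S\ref{hilb}), and then compare with previous results (\S\ref{prev}). The notation $A\ll B$ means $A\leq CB$ for a constant $C$.

\subsection{Entropy and Reduction Modulo Primes}\label{red}

If $X_n$ has law $\mu^n$, then by \cite{KV} Theorem 2.1
\begin{equation}
-\frac1n\log\mu^n(X_n)\to h,\qquad -\frac1n\log\left((\varphi_I)_*\mu^n\right)(\varphi_I(X_n))\to h_I
\label{smb}
\end{equation}
in probability. Each $\varphi_I(\Gamma)$ is discrete, because it preserves a lattice in the Lie algebra of $\prod_{m\in I}F_m$.

By Nori's theorem \cite{No}, $\Gamma_p$ has bounded index in $G(\F_p)$ for large $p$, and equals $G(\F_p)$ if $G$ is simply connected. Thus
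\begin{equation}
p^d\ll|\Gamma_p|\ll p^d.
\label{size}
\end{equation}
Theorem 1 of \cite{SV} states that if a finite symmetric set of integer matrices generates a group whose Zariski closure has perfect identity component, then its Cayley graphs modulo primes are expanders. We apply this to $SS^{-1}$. This set generates $\Gamma$ if $\mu(1)>0$. In the other case it generates a subgroup of index at most two, which reduces onto $\Gamma_p$ for large $p$ by Nori's theorem. Convolution by $\mu*\check\mu$, where $\check\mu(g)=\mu(g^{-1})$, is a positive operator. So there is $\varrho<1$ such that, for large $p$ and every function $f$ on $\Gamma_p$ of sum zero,
\begin{equation}
\|f*\mu_p\|_2\leq\varrho\|f\|_2.
\label{gap}
\end{equation}

By Noether normalization we fix a finite morphism $\pi:G\to{\bf A}^d$ given by $d$ integral linear forms in the matrix entries. For large $p$ the fibres of $\pi:\Gamma_p\to\F_p^d$ have bounded size.

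\begin{lemma}
Given $D$ and $\eta>0$, there is $r$ such that $\mu^r(P=0)\leq\eta$ for every polynomial $P$ of degree at most $D$ which is not identically zero on $G$.
\label{escape}
\end{lemma}

\pf{Lemma \ref{escape}} The image under $\pi$ of $G\cap\{P=0\}$ lies on a hypersurface of degree at most $D\deg G$. Its integer points are then zeros of a primitive integral polynomial of at most this degree, which has $O(Dp^{d-1})$ zeros in $\F_p^d$. By (\ref{size}), the reduction of $\Gamma\cap\{P=0\}$ has $u_p$--measure $O(D/p)$. Choose $p$ so that this is at most $\eta/2$, and then use (\ref{gap}) to choose $r$ with $\Delta_p(r)\leq\eta/2$. \qed

\subsection{Hilbert Functions}\label{hilb}

For a closed set $Y\subset{\bf A}^e$ let ${\rm H}(Y,D)$ be the dimension of the space of restrictions to $Y$ of polynomials of degree at most $D$. Suppose $Y$ has pure dimension $j$. Chardin \cite{Ch} proved that
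\begin{equation}
{\rm H}(Y,D)\leq\binom{D+j}{j}\deg Y.
\label{upper}
\end{equation}
Suppose moreover that $Y$ is a union of irreducible components of a set defined by equations of degree at most $D$, and put $t_0=(e-j)(D-1)$. Then Chardin and Philippon (\cite{CP} Corollaire 3) proved that
\begin{equation}
{\rm H}(Y,t)\geq\binom{t-t_0+j}{j}\deg Y\quad\mbox{for }t>t_0.
\label{lower}
\end{equation}

\begin{lemma}
Let $Z\subset{\bf A}^e$ have pure dimension $k$ and let $D\geq1$. Let $B$ be the common zero set of the polynomials of degree at most $D$ which vanish on $Z$, and $B_j$ the union of its components of dimension $j$. Then
$$
\deg B_j\ll D^{k-j}\deg Z,
$$
with a constant depending only on $e$.
\label{base}
\end{lemma}

\pf{Lemma \ref{base}} The standard monomials of the ideal of $B_j$, for a graded order, are closed under taking divisors. Dividing exponents by $e+1$ and rounding down therefore gives ${\rm H}(B_j,(e+1)D)\leq(e+1)^e{\rm H}(B_j,D)$. Also ${\rm H}(B_j,D)\leq{\rm H}(B,D)={\rm H}(Z,D)$. Now apply (\ref{lower}) to $B_j$ with $t=(e+1)D$, and (\ref{upper}) to $Z$. \qed

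\subsection{Connection with Previous Results}\label{prev}

The lower bound for the mixing time in terms of Avez entropy is discussed by Bordenave and Lacoin \cite{BL}. They show that it is attained when the group has the rapid decay property and its finite actions converge strongly to the regular representation. Cutoff for expanders is also known under a Sarnak--Xue density bound on the spectrum \cite{BL,GK} and under a long--range expansion hypothesis \cite{Al}. These hypotheses are not known for the congruence quotients of a general $\Gamma$. Our only spectral input is (\ref{gap}), with no control on $\varrho$.

The results closest in form to ours concern affine recursions. Eberhard and Varj\'u \cite{EV} found the mixing time of the Chung--Diaconis--Graham process for almost all moduli. Breuillard and Varj\'u \cite{BV} proved cutoff for the $ax+b$ chain for most primes and most multipliers, assuming the Riemann hypothesis for Dedekind zeta functions.

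Several ideas in the proof are borrowed. Following the components of a base locus under translation comes from the zero and interpolation estimates on commutative groups, for instance those of Philippon \cite{Ph} and of Fischler and Nakamaye \cite{FN}. The passage to primes combines Gallagher's larger sieve \cite{Ga} with the determinant method \cite{HB}. For trivial $H$, Theorem \ref{expand} below is closely related to Ledrappier's description of the Poisson boundary of a discrete linear group \cite{Le}. Lemma \ref{kakeya} belongs with the Kakeya and Brascamp--Lieb inequalities of Guth \cite{Gu}, Zhang \cite{Zh} and Duncan \cite{Du}. We prove it by prescribing a Monge--Amp\`ere measure, as Demailly does in \cite{De}.

Our argument has two limitations. It averages over $p$, so the exceptional primes remain open. It also uses the discreteness of $\Gamma$, so it does not cover matrices with denominators.

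\section{Random Walks on Homogeneous Spaces}\label{hom}

In \S\ref{gen} we attach to a subgroup $H$ a representation and an auxiliary group $J$ with $\dim J\leq\dim H$. In \S\ref{kak} we bound the number of points of a set which lie near a coset of $J$. These two steps are combined in \S\ref{exp} to prove Theorem \ref{expand}, which is the only result of this section used later.

\subsection{General Properties}\label{gen}

Over $\C$ write $\bar G=G_1\times\cdots\times G_\nu$ with $G_i$ simple. Fix a maximal compact subgroup $K=\prod K_i$, a maximal torus of $K$, and a pair of opposite Borel subgroups containing it. All representations carry $K$--invariant Hermitian norms.

Let $W$ be a non--trivial irreducible representation of $\bar G$, with a highest weight vector $v$ of norm one, and let $v^*=\langle\,\cdot\,,v\rangle\in W^*$. The stabilizers $Q$ of $[v]$ and $Q^-$ of $[v^*]$ are opposite parabolic subgroups. Let $L=Q\cap Q^-$, let $L'$ be its derived group, and let $U$ be the unipotent radical of $Q^-$. We define $J=J(W)$ to be the smallest normal subgroup of $Q$ containing $L'$. It is closed and connected. Its Lie algebra is
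\begin{equation}
\mathfrak j=\sum_{t\geq0}({\rm ad}\,\mathfrak u^+)^t\,\mathfrak l',
\label{jj}
\end{equation}
where $\mathfrak u^+$ is the Lie algebra of the unipotent radical of $Q$. All these groups are products over $i$, and we write $Q_i$ and $J_i$ for the factors of $Q$ and $J$.

The next two lemmas are forms of the local structure theorem of Brion, Luna and Vust \cite{BLV}.

\begin{lemma}
There is a finite list of non--trivial irreducible representations of $\bar G$ with the following property. Every connected perfect algebraic subgroup $H\neq\bar G$ fixes a non--zero vector in some $W$ from the list with $\dim J(W)\leq\dim H$.
\label{list}
\end{lemma}

\pf{Lemma \ref{list}} We first treat a single $H$. It has no non--trivial characters, so $X=\bar G/H$ is quasi--affine. Each eigenvector in $\C[X]$ of the negative Borel subgroup spans a line whose stabilizer is parabolic. The stabilizer for a product of eigenvectors is the intersection of their stabilizers. So there is an eigenvector $v^*$ whose stabilizer $Q^-$ is contained in all the others. Let $W^*\subset\C[X]$ be the irreducible module which it generates. Evaluation at the base point is a non--zero $H$--fixed vector of $W$, and $W$ is non--trivial since $\C[X]\neq\C$.

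Let $U_0$ be the unipotent radical of the negative Borel subgroup. The group $P=L'U$ contains $U_0$ and fixes every eigenvector, hence all of $\C[X]^{U_0}$. As $X$ is quasi--affine, $\C(X)^{U_0}$ is the fraction field of this ring and all $U_0$--orbits are closed (see \cite{PV}). By Rosenlicht's theorem the general orbits of $P$ and $U_0$ have the same dimension. Hence $Px=U_0x$ for general $x$, and $P/P_x$ is contractible. The inclusion $P_x\subset P$ is then a homotopy equivalence, so $P_x$ contains a maximal compact subgroup of $P$. Taking the Zariski closure, $P_x$ contains $uL'u^{-1}$ for some $u\in U$.

Let $\mathfrak h_x$ be the Lie algebra of the stabilizer of $x$ in $\bar G$, and let $E$ be the span of the Pl\"ucker vectors of all the $\mathfrak h_x$. Grade $E$ by a one--parameter subgroup $\chi$ of the centre of $L$ with positive weights on $\mathfrak u^+$. For general $x$ the Pl\"ucker vector of $\mathfrak h_x$ has a non--zero component in the top degree of $E$. This component is unchanged by $U$, so after replacing $x$ by $u^{-1}x$ we may also assume $\mathfrak l'\subset\mathfrak h_x$. The limit of $\Ad(\chi(t))\mathfrak h_x$ as $t\to\infty$ contains $\mathfrak l'$. Its Pl\"ucker vector has top degree, so it is stable under $\mathfrak u^+$. By (\ref{jj}) it contains $\mathfrak j$, and $\dim J\leq\dim H$.

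Finally, the perfect subalgebras of a given dimension $k<d$ are algebraic and form a locally closed subset of a Grassmannian. For each $W$ with $\dim J(W)\leq k$, those which kill a non--zero vector of $W$ form a closed subset. We have just shown that these countably many closed subsets cover. Since $\C$ is uncountable, finitely many of them cover. \qed

\begin{lemma}
There is a $Q^-$--equivariant morphism $\rho$ from the chart $\{v^*\neq0\}\subset\pp(W)$ onto the orbit $U[v]\simeq U$.
\label{retract}
\end{lemma}

\pf{Lemma \ref{retract}} Let $\mathfrak g$ be the Lie algebra of $\bar G$. The annihilator $W_0\subset W$ of $\mathfrak g v^*$ is stable under $Q^-$ and has codimension $\dim U+1$. So the chart maps equivariantly to the affine space $\{v^*\neq0\}\subset\pp(W/W_0)$, of dimension $\dim U$. If $Y\in{\rm Lie}(U)$ and $Yv\in W_0$, then $\|Yv\|^2=v^*(Y^*Yv)=0$, whence $Y=0$. Thus the image of $[v]$ has trivial stabilizer in $U$. Its orbit is open, and it is closed because $U$ is unipotent. This identifies the affine space with $U[v]$. \qed

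\medskip

We identify the orbit of $[v]$ with $\prod G_i/Q_i$. For $\xi=gQ_i$ put $\mathfrak j_\xi=\Ad(g){\rm Lie}(J_i)$, and let $p_\xi$ be a unit Pl\"ucker vector of this subspace. Let $\hh_i$ be the set of functions on $G_i/Q_i$ which have $K_i$--mean one and are of the form
$$
\xi\mapsto\phi(p_\xi,p_\xi),
$$
with $\phi$ a positive semidefinite Hermitian form on the span of the $p_\xi$. This is a compact convex set of continuous functions. In particular it is equicontinuous. If $J_i$ is trivial or equal to $G_i$, then $\hh_i=\{1\}$. We also view the elements of $\hh_i$ as functions on $\prod G_i/Q_i$.

\begin{lemma}
Given $\eta>0$, there are $r$ and $c>0$ with the following property. For all $z\in W\setminus\{0\}$, $k\in K$ and $f\in\bigcup_i\hh_i$, an element $w$ of law $\mu^r$ satisfies
$$
|v^*(kwz)|\geq c\|wz\|\quad\mbox{and}\quad f\left(k^{-1}\rho([kwz])\right)\geq c
$$
with probability at least $1-\eta$. The same $r$ and $c$ may be used for finitely many $W$.
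\label{generic}
\end{lemma}

\pf{Lemma \ref{generic}} Fix $([z],k,f)$. As $W$ is irreducible, the map $g\mapsto\rho([kgz])$ is defined on a non--empty open subset of $G$. By equivariance its image is $U[v]$, which is dense in $\bar G/Q$. The zeros of $f$ lie in a proper hyperplane section for the Pl\"ucker map. So the elements $g$ at which one of the two left hand sides vanishes lie on a hypersurface of $G$, of degree bounded in terms of $W$. Lemma \ref{escape} gives an $r$, independent of the triple, for which both are positive with probability at least $1-\eta$. The measure $\mu^r$ has finite support, so a positive lower bound holds on a neighbourhood of the triple. The space of triples is compact, and the lemma follows. \qed

\subsection{A Kakeya Inequality for Cosets}\label{kak}

Give $G_i$ the left invariant Hermitian metric defined by the norm on its Lie algebra. Choose a maximal $1$--separated subset, and partition $G_i$ into {\em cells} by assigning each point to a nearest element of this subset. Cells have diameter at most $2$, and a ball of given radius meets a bounded number of them. Put
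$$
\gamma_i=\frac{\dim J_i}{\dim G_i}.
$$

\begin{lemma}
Let $\Omega\subset G_i$ be compact and let $c>0$. Suppose $\Sigma\subset G_i$ is a union of at most $M$ cells, $M\geq 1$. Then one can assign to each $a\in\Sigma$ a function $f_a\in\hh_i$ so that, for every $g\in G_i$, the set
$$
\left\{a\in\Sigma:\ a\in gJ_ib\ \mbox{ for some $b\in\Omega$ with }f_a(b^{-1}Q_i)\geq c\right\}
$$
meets $O(M^{\gamma_i})$ cells. The constant does not depend on $\Sigma$, $M$ or $g$.
\label{kakeya}
\end{lemma}

\pf{Lemma \ref{kakeya}} Let $e=\dim G_i$ and $j=\dim J_i$. The cases $j=0$ and $j=e$ are trivial, so assume $0<j<e$. Fix a smooth projective compactification of $G_i$ with a Fubini--Study form $\omega_0$. Choose a smooth non--negative form $\Phi$ of top degree, compactly supported in $G_i$ and of mass $O(M)$, which dominates $e!$ times the Riemannian volume on the $1$--neighbourhood of $\Sigma$. Yau's theorem \cite{Ya} states that every smooth positive volume form with the right total mass is the top power of a K\"ahler form in a given K\"ahler class. So there is a K\"ahler form $\omega$ with
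$$
\omega^e=\Phi+\omega_0^e,\qquad[\omega]=t[\omega_0],\qquad t\ll M^{1/e}.
$$
The varieties $gJ_ib$ form an algebraic family, so their closures have bounded degree. Hence
\begin{equation}
\int_{gJ_ib}\omega^j\ll M^{j/e}\quad\mbox{for all }g,b\in G_i.
\label{degree}
\end{equation}

By left translation we view $\omega_x$ as a positive Hermitian operator on ${\rm Lie}(G_i)$. Its determinant is at least $1$ on the $1$--neighbourhood of $\Sigma$. For a subspace $E$, with orthogonal projection $\Pi_E$, write $\det(\omega_x|E)$ for the determinant of the restricted Hermitian form. Jensen's inequality, in an orthonormal basis of $E$ which diagonalizes this form, gives
$$
\log\det(\omega_x|E)\geq{\rm tr}(\Pi_E\log\omega_x).
$$
The adjoint representation is irreducible, so by Schur's lemma the $K_i$--mean of $\Pi_{\mathfrak j_\xi}$ is $j/e$ times the identity. By Jensen's inequality again, the mean of $\xi\mapsto\det(\omega_x|\mathfrak j_\xi)$ is at least $(\det\omega_x)^{j/e}$. Let $\phi_x\in\hh_i$ be this function divided by its mean. On the $1$--neighbourhood of $\Sigma$ we then have
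\begin{equation}
\det(\omega_x|\mathfrak j_\xi)\geq\phi_x(\xi).
\label{point}
\end{equation}

Choose a ball $B$ about $1$ in $G_i$, of radius less than one, so small that $|f(b\xi)-f(\xi)|\leq c/2$ for all $f\in\hh_i$, $b\in B^2$ and $\xi$. We define $f_a$ to be the average of $\phi_x$ over $x\in aB$.

The tangent space of $gJ_ib$ at any point is $\mathfrak j_{b^{-1}Q_i}$ after left translation. Under $y\mapsto gyb$ its Riemannian volume pulls back to left Haar measure on $J_i$, times a positive continuous function of $b$. Integrating (\ref{degree}) over $b$ thus gives
\begin{equation}
\int_{\Omega B^2}\int_{J_i}\det\left(\omega_{gyb}\,|\,\mathfrak j_{b^{-1}Q_i}\right)dy\,db\ll M^{j/e}.
\label{double}
\end{equation}

Choose one point $a=gy_ab_a$ of the set in the statement from each cell which it meets, with $y_a\in J_i$ and $b_a$ as in the statement. Let $B'$ be a neighbourhood of $1$ in $J_i$ such that $b^{-1}B'b\subset B$ for all $b\in\Omega$. If $y\in y_aB'$, then $a$ is at bounded distance from $gy$. So the regions $y_aB'\times b_aB^2$ have bounded overlap. For $y=y_ay'$ and $b=b_ab'$ in such a region,
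$$
gyb=a\,(b_a^{-1}y'b_a)\,b'.
$$
When $y'$ is fixed and $b'$ runs over $B^2$, this point $x$ covers $aB$. By (\ref{point}) and the choice of $B$, the integrand at $x\in aB$ is at least $\phi_x(b_a^{-1}Q_i)-c/2$, whose average is at least $c/2$. Each region therefore contributes at least $\frac c2{\rm vol}(B'){\rm vol}(B)$ to (\ref{double}). This bounds the number of cells. \qed

\subsection{Expansion of Finite Sets}\label{exp}

We can now prove the main theorem of this section.

\begin{theorem}
Let $\theta,\epsilon>0$ and let $\tau$ be large in terms of $\mu,\theta,\epsilon$. Let $H$ be any algebraic subgroup of $G$ over $\C$. Suppose $E,E'\subset G/H$ are finite sets such that
$$
\mu^\tau\{s:\ sz\in E'\}\geq\theta\quad\mbox{for all }z\in E.
$$
Then
$$
|E'|\geq\exp\left(\left(\frac{d-\dim H}{\kappa}-\epsilon\right)\tau\right)|E|.
$$
\label{expand}
\end{theorem}

\pf{Theorem \ref{expand}} We may assume $H\neq G$ and $\theta\leq1$, and it is enough to obtain $6\epsilon$ in place of $\epsilon$.

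\smallskip
{\em Reduction to a perfect subgroup.} Let $H_1$ be the last term of the derived series of the identity component of $H$. The group $H/H_1$ is virtually solvable, hence amenable as a discrete group. It acts on the right on $G/H_1$, simply transitively on the fibres over $G/H$. Choose a lift $\tilde z\in G/H_1$ of each point $z$. When $z\in E$, $s\in S^\tau$ and $sz\in E'$, we have $s\tilde z=\widetilde{sz}\,t$ with $t$ in a finite set $T\subset H/H_1$. Take a non--empty finite set $T'\subset H/H_1$ with $|TT'|\leq2|T'|$. Then $\tilde ET'$ and $\tilde E'TT'$ satisfy the hypothesis, and the ratio $|E'|/|E|$ has at most doubled. So we may assume that $H$ is connected and perfect.

Lemma \ref{list}, applied to the image of $H$ in $\bar G$, now gives an equivariant map $\psi:G/H\to\pp(W)$. Here $W$ belongs to a finite list and $\dim J(W)\leq\dim H$. The constants below may depend on $W$.

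\smallskip
{\em Galois conjugates.} The group ${\rm Aut}(\C)$ permutes the $G_i$, and its orbits correspond to the factors $F_m$. Choose one automorphism $\sigma$ for each permutation which occurs. The conjugate representation $W^\sigma$ comes with a $\Gamma$--equivariant bijection $z\mapsto z^\sigma$ from $\pp(W)$ to $\pp(W^\sigma)$, and $J(W^\sigma)$ is conjugate to $\sigma(J(W))$. Let $\gamma_i^\sigma$ be the exponents of \S\ref{kak} for $W^\sigma$. If $G_i\subset F_m$, the mean of $\gamma_i^\sigma$ over $\sigma$ is $1-\alpha_m$, where
$$
\alpha_m=1-\frac{\dim(J(W)\cap F_m)}{\dim F_m}.
$$
Number the $F_m$ so that $\alpha_1\geq\cdots\geq\alpha_b$, and put $\alpha_{b+1}=0$. Number the $G_i$ so that the factors of $F_1$ come first, then those of $F_2$, and so on.

\smallskip
{\em The image of a point locates the group element.} Apply Lemma \ref{generic} to all the $W^\sigma$ with $\eta=\theta/(4\nu\cdot\nu!)$, obtaining $r$ and $c$. Put $n=\tau-r$. We describe the next construction for $W$, and carry it out in the same way for each $W^\sigma$.

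For $a\in S^n$ write its image in $\bar G$ as $(a_1,\ldots,a_\nu)=q_ak_a$, with $q_a\in Q^-$ and $k_a\in K$. Suppose that $z\in\pp(W)$, represented by a unit vector, satisfies
\begin{equation}
|v^*(k_az)|\geq c.
\label{good1}
\end{equation}
Then $\rho(k_az)=u[v]$ with $u$ in a fixed compact subset of $U$. Put
$$
\xi(a,z)=k_a^{-1}u[v].
$$
Let $y=az$ and write $\rho(y)=g_y[v]$ with $g_y\in U$. By equivariance $g_y[v]=q_au[v]$, so $l=g_y^{-1}q_au$ lies in $Q\cap Q^-=L$. Thus
$$
q_ak_a=g_y\,l\,u^{-1}k_a.
$$
The element $l$ is the Levi component of $q_a$, so $l$ and $l^{-1}$ have norm $e^{O(n)}$. Since $L/L'$ is a torus, there is a compact set $\Omega_0\subset L$ such that all these $l$ lie in $n^{O(1)}$ sets of the form $l_0L'\Omega_0$. Recall that $L'\subset J$ and that $L$ fixes $[v]$. We conclude that for each $i$
\begin{equation}
a_i\in gJ_ib_i,\qquad b_i\in\Omega_i,\qquad b_i^{-1}Q_i=\xi(a,z)_i.
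\label{coset}
\end{equation}
Here $\Omega_i\subset G_i$ is a fixed compact set, and $g$ lies in a set of $n^{O(1)}$ elements which depends on $y$ but not on $a$.

\smallskip
{\em Good pairs.} Let $A$ be the set of $a\in S^n$ at which all the quantities in (\ref{smb}) are within $\epsilon$ of their limits. For large $n$ we have $\mu^n(A)\geq1-\theta/4$. Call $a,a'\in A$ {\em $i$--equivalent} if $a_t$ and $a'_t$ lie in the same cell for every $t\leq i$. Let $N_i(a)$ be the size of the $i$--class of $a$, rounded down to a power of $2$, and call $(N_0(a),\ldots,N_\nu(a))$ the {\em type} of $a$. There are $n^{O(1)}$ types. The $\nu$--classes have bounded size, because $\Gamma\to\bar G$ has finite kernel and discrete image.

Fix a type $(N_i)$ and put $M_i=2N_{i-1}/N_i$. The elements of this type in a given $(i-1)$--class belong to at most $M_i$ different $i$--classes. Their $i$-th coordinates therefore lie in a union $\Sigma$ of at most $M_i$ cells. Apply Lemma \ref{kakeya} to each such $\Sigma$, with $\Omega_i$ and $c$. This assigns a function $f_{a,i}\in\hh_i$ to every $a\in A$ and every $i$.

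Call a pair $(a,z)\in A\times\pp(W)$ {\em good} if (\ref{good1}) holds, if $f_{a,i}(\xi(a,z))\geq c$ for all $i$, and if the corresponding conditions hold for each $z^\sigma\in\pp(W^\sigma)$. Let $a$ and $w$ be independent, with laws $\mu^n$ and $\mu^r$. By Lemma \ref{generic}, applied for each fixed $a$,
\begin{equation}
{\rm Prob}\left((a,wz)\mbox{ is good}\right)\geq1-\theta/2\quad\mbox{for every }z\in\pp(W).
\label{often}
\end{equation}

\smallskip
{\em Counting.} Fix $y\in\pp(W)$ and a type. Let $R$ be the number of $a$ of this type for which $(a,a^{-1}y)$ is good. By (\ref{coset}) and Lemma \ref{kakeya}, these elements meet at most $n^{O(1)}M_i^{\gamma_i^\sigma}$ of the $i$--classes inside any $(i-1)$--class. Hence $R\leq n^{O(1)}\prod_iM_i^{\gamma_i^\sigma}$ for every $\sigma$. Let $P_m$ be the product of the $M_i$ over the factors $G_i$ of $F_1\times\cdots\times F_m$. Taking the geometric mean over $\sigma$ gives
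\begin{equation}
R\leq n^{O(1)}\,P_b\prod_{m=1}^bP_m^{-(\alpha_m-\alpha_{m+1})}.
\label{count}
\end{equation}

We have $P_b\ll|A|\leq e^{(h+\epsilon)n}$. To bound $P_m$ from below, let $I=\{1,\ldots,m\}$ and let $G_i$ be the last factor of $F_m$. As $\varphi_I(\Gamma)$ is discrete, $\varphi_I$ takes a bounded number of values on an $i$--class. By the definition of $A$, this gives $N_i\ll e^{(h-h_I+2\epsilon)n}$, while $N_0\gg e^{(h-\epsilon)n}$. Therefore
$$
P_m\geq N_0/N_i\gg e^{(h_I-3\epsilon)n}\geq e^{(d_I/\kappa-3\epsilon)n}.
$$
Summation by parts gives
$$
\sum_m(\alpha_m-\alpha_{m+1})d_{\{1,\ldots,m\}}=\sum_m\alpha_m\dim F_m=d-\dim J(W)\geq d-\dim H.
$$
Each element of $A$ has mass at most $e^{-(h-\epsilon)n}$. Inserting these bounds in (\ref{count}) and summing over types, we get
\begin{equation}
\mu^n\{a:\ (a,a^{-1}y)\mbox{ is good}\}\leq n^{O(1)}\exp\left(-\left(\frac{d-\dim H}{\kappa}-5\epsilon\right)n\right).
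\label{rare}
\end{equation}

Finally, $aw$ has law $\mu^\tau$. By the hypothesis and (\ref{often}),
\begin{eqnarray*}
\frac\theta2|E|&\leq&\sum_{z\in E}{\rm Prob}\left(awz\in E'\mbox{ and }(a,w\psi(z))\mbox{ is good}\right)\\
&\leq&\sum_{z'\in E'}\mu^n\{a:\ (a,a^{-1}\psi(z'))\mbox{ is good}\}.
\end{eqnarray*}
Together with (\ref{rare}) this proves Theorem \ref{expand}. \qed

\section{Proofs of Main Results}\label{proofs}

We prove Theorem \ref{zero} first, and then derive Theorem \ref{main} and Corollary \ref{cutoff}.

\pf{Theorem \ref{zero}} Fix $0<\beta<1/\kappa$ and $\lambda>2\log|S|+d\beta$. For integers $m\geq0$ and $0\leq k\leq d$ put
$$
e_k(m)=(d-k)(\beta m-\lambda k).
$$
We prove the following statement, in which $m$ is fixed.

\begin{quote}
$(*)_{m,k}$\quad As $\tau\to\infty$, the supremum of $\mu^{m\tau}(Z)$ over closed sets $Z\subset G$ of pure dimension $k$ with $\deg Z<\exp(e_k(m)\tau)$ tends to $0$.
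\end{quote}

If $k=d$ or $\beta m\leq\lambda k$, such a $Z$ is empty. This includes the case $m=0$. We argue by induction on $m$ and, for given $m$, by descending induction on $k$. So let $k<d$ and $\beta m>\lambda k$, and put
$$
\ell=\beta m+\lambda(d-2k)>0,\qquad D=\lceil e^{\ell\tau}\rceil.
$$
The identity $e_k(m)-e_j(m)=(j-k)(\beta m+\lambda(d-j-k))$ gives
\begin{eqnarray}
e_k(m)-(j-k)\ell&\leq&e_j(m)-\lambda\qquad\mbox{for }j>k,\label{up}\\
e_k(m)+\ell+2\log|S|&<&e_{k-1}(m-1)\qquad\mbox{for }k\geq1.\label{down}
\end{eqnarray}
Suppose that $(*)_{m,k}$ fails. Then there is $\delta>0$ such that, for arbitrarily large $\tau$, some $Z$ as above has $\mu^{m\tau}(Z)\geq\delta$.

Let $B$ and $B_j$ be attached to $Z$ and $D$ as in Lemma \ref{base}. For large $\tau$ we have $Z\subset B\subset G$. If $j>k$, that lemma and (\ref{up}) give $\deg B_j<\exp(e_j(m)\tau)$, so $B_j$ has mass $o(1)$ by $(*)_{m,j}$. Hence
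$$
Z'=Z\setminus\bigcup_{j>k}B_j
$$
satisfies $\mu^{m\tau}(Z')\geq\delta/2$. Call $y\in S^{(m-1)\tau}$ {\em popular} if $\mu^\tau\{s:sy\in Z'\}\geq\delta/4$. The popular points have $\mu^{(m-1)\tau}$--mass at least $\delta/4$.

Consider the triples $(V,s,s')$, where $V$ is a component of $Z$ and $s,s'\in S^\tau$, such that $s's^{-1}V\not\subset B$. For each one choose a polynomial $P$ of degree at most $D$ which vanishes on $Z$ but not identically on $s's^{-1}V$, and form the set
$$
\{y\in s^{-1}V:\ P(s'y)=0\}.
$$
Let $Z''$ be the union of these sets. It is empty if $k=0$, and otherwise empty or of pure dimension $k-1$. Translations are linear maps, so B\'ezout's theorem gives
$$
\deg Z''\leq|S|^{2\tau}D\deg Z.
$$
By (\ref{down}) and $(*)_{m-1,k-1}$, the set $Z''$ has $\mu^{(m-1)\tau}$--mass $o(1)$.

Now let $y\notin Z''$ be popular. Choose $s\in S^\tau$ with $sy\in Z'$ and a component $V$ of $Z$ through $sy$, and put $V_y=s^{-1}V$. Let $s'\in S^\tau$ be any element with $s'y\in Z'$. Then $s'V_y\subset B$, since otherwise $y$ would lie in $Z''$. No component of $B$ of dimension greater than $k$ passes through $s'y$. So $s'V_y$ is itself a component of $B_k$.

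Let $E$ be the set of the varieties $V_y$, and $E'$ the set of components of $B_k$. We have shown that $\mu^\tau\{s':s'V\in E'\}\geq\delta/4$ for all $V\in E$. The $G$--orbit of a $k$--dimensional variety has the form $G/H$ with $\dim H\leq k$, and the degree is constant on it. Apply Theorem \ref{expand} on each orbit, with some $\epsilon'<1/\kappa-\beta$, and add the results. Since $\deg B_k\ll\deg Z$ by Lemma \ref{base}, we find
$$
\sum_{V\in E}\deg V\ll\exp\left(\left(e_k(m)-\frac{d-k}{\kappa}+\epsilon'\right)\tau\right).
$$
As $e_k(m-1)=e_k(m)-(d-k)\beta$, the sum is less than $\exp(e_k(m-1)\tau)$ for large $\tau$. But the union of the varieties in $E$ contains every popular point outside $Z''$, so its mass is at least $\delta/4-o(1)$. This contradicts $(*)_{m-1,k}$ and completes the induction.

Given $\epsilon$, choose $\beta$ close to $1/\kappa$ and then $m$ large, so that $e_k(m)/m>(1-\epsilon)(d-k)/\kappa$ for all $k<d$. For large $n$ put $\tau=\lfloor n/m\rfloor$. The number $\mu^n(Z)$ is an average of the $\mu^{m\tau}$--masses of translates of $Z$. So the theorem follows from $(*)_{m,k}$. \qed

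\pf{Theorem \ref{main}} For $(i)$, choose $I$ with $\kappa=d_I/h_I$ and let $n=\lfloor(1-\epsilon)\kappa\log p\rfloor$. By (\ref{smb}), all but $o(1)$ of $\mu^n$ is carried by at most $p^{(1-\epsilon/2)d_I}$ cosets of $\Gamma\cap\ker\varphi_I$. The kernel is a fixed $\Q$--variety of dimension $d-d_I$, so each coset reduces to $O(p^{d-d_I})$ elements. By (\ref{size}) their union has $u_p$--measure $o(1)$.

We turn to $(ii)$. Let $\delta=\epsilon/3$, let $\eta>0$ be small, and for large $x$ put
$$
n=\lceil\kappa\log x\rceil,\qquad D=\lfloor x^{1-\eta}\rfloor,\qquad R=\binom{D+d}{d}.
$$
For a set $T\subset S^n$ with $R$ elements, let $\det T$ be the determinant of the values of the monomials of degree at most $D$ at the points $\pi(t)$, $t\in T$. It is an integer, defined up to sign. Call $T$ a {\em basis} if $\det T\neq0$. A subset of $S^n$ which contains no basis lies on a hypersurface of $G$ of degree at most $D\deg G$. By Theorem \ref{zero} its $\mu^n$--mass is less than $\delta$.

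Starting from $\mu^n$, choose a basis in the support and subtract the largest multiple of its uniform probability which leaves a non--negative measure. Repeat as long as the support contains a basis. The support shrinks at each step, so we end with
$$
\mu^n=\sum_Tc_T\,u_T+\mu',\qquad c_T\geq0.
$$
Here $u_T$ is the uniform probability on the basis $T$, and $\mu'\geq0$ has mass less than $\delta$.

Let $R_p(T)$ be the size of the image of $T$ in $\Gamma_p$. Subtracting rows which are congruent modulo $p$ shows that $p^{R-R_p(T)}$ divides $\det T$. The entries of the determinant are at most $e^{O(nD)}$ in absolute value, so $\log|\det T|\ll RnD$. Therefore
$$
\sum_p\log p\ \sum_Tc_T\left(1-\frac{R_p(T)}{R}\right)\ll nD\ll x^{1-\eta}\log x.
$$
Thus the inner sum is at most $\delta$ for all but $O(x^{1-\eta})$ of the primes in $(x/2,x]$.

Let $p$ be such a prime. In each basis keep one element from each residue class which occurs. This gives a decomposition $\mu_p^n=\mu_1+\mu_2$ into non--negative measures, where $\mu_1\leq1/R$ at every point and $\mu_2$ has mass at most $2\delta$. In particular $\|\mu_1\|_2\leq R^{-1/2}$. By (\ref{gap}), (\ref{size}) and the Cauchy--Schwarz inequality,
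$$
\Delta_p(n+t)\leq2\delta+\varrho^t\left(\frac{|\Gamma_p|}{R}\right)^{1/2}\leq2\delta+O\left(\varrho^tx^{\eta d/2}\right).
$$
Take $t=\lfloor\frac12\epsilon\kappa\log x\rfloor$ and fix $\eta<1$ with $\eta d<\epsilon\kappa\log(1/\varrho)$. For large $x$ the right hand side is at most $\epsilon$, and $n+t\leq(1+\epsilon)\kappa\log p$. Since $\Delta_p$ is non--increasing, summing over dyadic ranges of $p$ proves $(ii)$ with $c=\eta$. \qed

\pf{Corollary \ref{cutoff}} For $i\geq2$ let ${\cal E}_i$ be the set of primes at which the inequality of Theorem \ref{main} $(ii)$ fails with $\epsilon=1/i$. These sets increase with $i$, and each has density zero among the primes. Choose $x_2<x_3<\cdots$, tending to infinity, so that ${\cal E}_i$ contains a proportion at most $1/i$ of the primes up to $x$ whenever $x\geq x_i$. Then $\bigcup_i({\cal E}_i\cap[x_i,x_{i+1}))$ has density zero. Along its complement, $\Delta_p((1+\epsilon)\kappa\log p)\to0$ for every $\epsilon>0$. With Theorem \ref{main} $(i)$, this is cutoff.

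If $\bar G$ is $\Q$--simple, then $\kappa=d/h$, since dividing by a finite normal subgroup does not change the Avez entropy. The last assertion now follows from (\ref{size}). \qed

\end{document}
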